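\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ex}{ex}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathscr T}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{An Erd\H{o}s--Stone theorem for metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a finite connected graph with its shortest-path metric, and let $k=\lceil \diam(H)/2\rceil$. We prove that the largest subset without an isometric copy of $H$ that can be guaranteed in an $n$-point metric space has size $n^{1-1/k+o(1)}$. Thus the exponent depends on $H$ only through its diameter. This yields a converse to the nonlinear Dvoretzky theorem that applies to every target space. In particular, for each $\alpha>0$ there is a compact metric space of Hausdorff dimension $\alpha$ in which, for every $k$, every subset of dimension greater than $(1-1/k)\alpha$ contains a rescaled copy of every finite graph of diameter at most $2k$.
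\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We say that $(X,d_X)$ embeds into $(Y,d_Y)$ with distortion $D\ge 1$ when some $f:X\to Y$ and some $\lambda>0$ satisfy
$$
\forall x,y\in X,\qquad \lambda d_X(x,y)\le d_Y(f(x),f(y))\le D\lambda d_X(x,y).
$$
If $D=1$ then $f(X)$ is a \emph{rescaled copy} of $X$, and if also $\lambda=1$ then it is an \emph{isometric copy}.

The search for a metric counterpart of Dvoretzky's theorem~\cite{Dvo} began with Bourgain, Figiel and Milman~\cite{BFM}. For a class $\T$ of metric spaces, let $R_\T(n,D)$ be the largest $s$ such that every $n$-point metric space has an $s$-point subset that embeds with distortion $D$ into a member of $\T$. We write $R(n,D)$ when the target is Hilbert space. The following estimates are due to Bartal, Linial, Mendel and Naor, to Mendel and Naor, and to Naor and Tao.

\begin{theorem}[\cite{BLMN,MN07,NT}]\label{thm:finite known}
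For $D\in(1,2)$ the function $R(n,D)$ has order $\log n$. There is a universal constant $c>0$ such that for $D>2$ and all large $n$,
$$
n^{1-2e/D}\le R(n,D)\le n^{1-c/D}.
$$
The lower bound is attained by a subset that embeds with distortion $D$ into an ultrametric space.
\end{theorem}

Tao asked for the corresponding statement with Hausdorff dimension $\dim_H$ in place of the logarithm of the cardinality. It was found by Mendel and Naor; see~\cite{Men} for a recent short proof of its positive half.

\begin{theorem}[{\cite[Thm.~1.4]{MN13}}]\label{thm:haus known}
There are universal constants $C,c>0$ for which the following holds for all $\alpha>0$ and $\e\in(0,1)$. A compact metric space of Hausdorff dimension $\alpha$ always contains a closed set of dimension at least $(1-\e)\alpha$ that embeds into an ultrametric space with distortion $C/\e$. In some compact space of dimension $\alpha$, no set of dimension at least $(1-\e)\alpha$ embeds into Hilbert space with distortion less than $c/\e$.
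\end{theorem}

The two halves of these theorems differ in scope. The positive halves produce almost ultrametric sets, which embed into every reasonable infinite-dimensional target. The negative halves come from spectral properties of expanders, so they are tied to the geometry of the target. The exact exponent has not been found for any $D>2$.

A set that embeds into a given target must avoid each finite metric space that does not. So the following extremal problem underlies all questions of this type.

\begin{question}\label{Q:ex}
For a finite metric space $H$, let $\ex(n,H)$ be the largest $s$ such that every $n$-point metric space has an $s$-point subset containing no isometric copy of $H$. How fast does $\ex(n,H)$ grow?
\end{question}

Call a finite metric space \emph{integral} if its distances are integers. Call it \emph{connected} if any two of its points are joined by a chain in which consecutive points are at distance $1$. Every finite connected graph has both properties. Our main result determines the exponent in Question~\ref{Q:ex} for all such spaces.

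\begin{theorem}\label{thm:main}
Let $H$ be a connected integral metric space with at least two points, and put $k=\lceil\diam(H)/2\rceil$. Then, as $n\to\infty$,
\begin{equation}\label{eq:main}
n^{1-\frac1k}\le \ex(n,H)\le n^{1-\frac1k+o(1)}.
\end{equation}
\end{theorem}

In the Erd\H{o}s--Stone theorem~\cite{ES} the Tur\'an density of a graph is governed by its chromatic number alone. In Theorem~\ref{thm:main} that role is played by the diameter: a geodesic of length $2k$ and an arbitrarily large and complicated graph of diameter $2k$ have the same exponent. The possible exponents are $0,\frac12,\frac23,\frac34,\ldots$. The passage from subpolynomial to polynomial growth at diameter $2$, which lies behind the threshold in Theorem~\ref{thm:finite known}, is the first of infinitely many jumps, one at each even integer.

The lower bound in~\eqref{eq:main} is the classical ball growing argument~\cite{Awe,LS}. The new part is the upper bound, which follows from the next theorem. For $k,m\in\N$ let $\Gamma_k^m$ be the grid $\{0,1,\ldots,2k\}^m$ with the $\ell_\infty$ metric.

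\begin{theorem}\label{thm:grid}
Fix $k,m\in\N$ and $\e>0$. For all sufficiently large $n$ there is an $n$-point integral metric space of diameter at most $2k$ in which every subset of size at least $n^{1-\frac1k+\e}$ contains an isometric copy of $\Gamma_k^m$.
\end{theorem}

If $H$ is integral and $\diam(H)\le 2k$, then the Fr\'echet map
\begin{equation}\label{eq:frechet}
x\longmapsto \big(d_H(x,y)\big)_{y\in H}
\end{equation}
is an isometric embedding of $H$ into $\Gamma_k^{|H|}$. So Theorem~\ref{thm:grid} gives the upper bound in~\eqref{eq:main}, even when $H$ is not connected. The point is that the exponent in Theorem~\ref{thm:grid} does not depend on $m$. For comparison, the metric composition method of~\cite{BLMN}, applied to an $h$-point space $H$, forces a rescaled copy of $H$ only above the exponent $\log(h-1)/\log h$.

Theorem~\ref{thm:main} also settles the order of growth in the associated coloring problem.

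\begin{corollary}\label{cor:color}
Let $H$ and $k$ be as in Theorem~\ref{thm:main}. The smallest metric space in which every $r$-coloring of the points leaves a monochromatic isometric copy of $H$ has $r^{k+o(1)}$ points, as $r\to\infty$.
\end{corollary}

In the setting of Theorem~\ref{thm:haus known}, one space serves for all $k$ and all $H$ at once.

\begin{theorem}\label{thm:haus}
For every $\alpha\in(0,\infty)$ there is a compact metric space $Y_\alpha$ with $\dim_H(Y_\alpha)=\alpha$ that has the following property. If $k\in\N$ and $S\subseteq Y_\alpha$ satisfy
$$
\dim_H(S)>\Big(1-\frac1k\Big)\alpha,
$$
then $S$ contains a rescaled copy of every finite integral metric space of diameter at most $2k$.
\end{theorem}

In particular, a subset of $Y_\alpha$ of full dimension contains a rescaled copy of every finite metric space with rational distances. The loss $1/k$ is optimal up to a universal constant factor, for each connected $H$ separately. Indeed, a connected integral space of diameter $\Delta$ does not embed into an ultrametric space with distortion less than $\Delta$. By Theorem~\ref{thm:haus known}, its rescaled copies can therefore be avoided at the cost of a fraction $O(1/\Delta)$ of the dimension.

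\subsection{An overview of the proof of Theorem~\ref{thm:grid}}

Consider first the Hamming space $V^k$ over a large alphabet $V$ of size $q$. A subset that is much larger than $q^{k-1}$ has many points on a typical axis-parallel line, so it contains a path that changes the $k$ coordinates one after another. Now replace the discrete metric on $V$ by the metric of a random graph, whose nonzero distances are $1$ and $2$. The lines are unchanged, but the diameter doubles. Any $C\log q$ points of a line include two points at distance $2$ together with a midpoint, so the path can be upgraded to a geodesic of length $2k$. This is where half of the diameter enters the exponent.

The grid $\Gamma_k^m$ is an $\ell_\infty$ product of $m$ geodesics. We look for it in the $\ell_\infty$ product of $K$ copies of $V^k$, which we call blocks, where $K$ is much larger than $m$. A subset $S$ of the relevant size can be an error-correcting code, and then it contains no Cartesian product supported on few blocks. We therefore let the desired copy of the grid move in \emph{all} blocks. In $m$ of them it follows geodesics, and in each of the others it is confined to a line.

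The blocks are processed one at a time, in the manner of the inductive proof of the Sauer--Shelah lemma~\cite{Sau,She}. Each block either supplies a geodesic, at the price of a bounded power of $q$, or it can be confined to a line at the price of about $q^{k-1}$. If $S$ is large then the second alternative cannot occur too often.

One difficulty remains. Lines have diameter $2$, whereas neighbors in the grid have to be at distance $1$, and the positions on the lines are dictated by $S$. We carry all these positions through the induction as labels. A sunflower argument makes each label either constant or fresh, and the randomness of the graph then provides all the required adjacencies simultaneously.

\subsection{Consequences for the nonlinear Dvoretzky problem}\label{sec:consequences}

The following is immediate from Theorems~\ref{thm:grid} and~\ref{thm:haus} and the embedding~\eqref{eq:frechet}.

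\begin{corollary}\label{cor:general}
Let $\T$ be any class of metric spaces and let $D\ge1$. Suppose that some finite integral metric space of diameter at most $2k$ does not embed with distortion $D$ into any member of $\T$. Then
\begin{equation}\label{eq:general}
R_\T(n,D)\le n^{1-\frac1k+o(1)},
\end{equation}
and every $S\subseteq Y_\alpha$ that embeds with distortion $D$ into a member of $\T$ has $\dim_H(S)\le(1-\frac1k)\alpha$.
\end{corollary}

So a single finite obstruction, of any size, already gives a density theorem. No spectral information about the target is needed. Discrete tori provide such obstructions in many cases.

\begin{theorem}\label{thm:targets}
For every $D\ge1$, the conclusions of Corollary~\ref{cor:general} hold in each of the following cases.
\begin{enumerate}
\item[(a)] The target is $L_p$ with $p\in[1,2]$, and $k=\lfloor D/2\rfloor+1$.
\item[(b)] $\T$ is the class of all complete $\mathrm{CAT}(0)$ spaces, or the target is $L_p$ with $p\in(2,\infty)$, and $k=\lfloor 2D\rfloor+1$.
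\item[(c)] The target is a Banach space $E$ of nontrivial type, and $k$ is an integer with $k\le C_ED$, where $C_E$ depends only on $E$.
\end{enumerate}
\end{theorem}

Together with Theorem~\ref{thm:finite known}, part (a) gives
\begin{equation}\label{eq:hilbert}
n^{1-\frac{2e}{D}}\le R(n,D)\le n^{1-\frac{2}{D+2}+o(1)}\qquad(D>2).
\end{equation}
The two losses in~\eqref{eq:hilbert} differ by a factor that tends to $e$ as $D\to\infty$. Parts (b) and (c) show that the exponent is $1-\Theta(1/D)$ for $\mathrm{CAT}(0)$ targets, and for every infinite-dimensional Banach space of nontrivial type (the lower bound passes from Hilbert space to such a space by Dvoretzky's theorem). For $\mathrm{CAT}(0)$ targets, Karamanlis and Kravaris~\cite{KK} recently obtained the upper bound $1-c/D^4$ on the exponent by using the Hamming cube.

When only one scale is present, the problem of Bourgain, Figiel and Milman can be solved exactly.

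\begin{theorem}\label{thm:exact}
Fix $D\ge1$ and put $k=\lfloor D/2\rfloor+1$. Let $s(n)$ be the largest $s$ such that every $n$-point integral metric space of diameter at most $2D$ has an $s$-point subset that embeds into Hilbert space with distortion $D$. Then $s(n)=n^{1-\frac1k+o(1)}$. The same holds if the target is $L_p$ with $p\in[1,2]$, or the class of ultrametric spaces.
\end{theorem}

\subsection{Related work and remaining questions}

Qualitative Ramsey theorems for finite metric spaces go back to Matou\v sek~\cite{Mat} for bi-Lipschitz copies. For isometric copies see Ne\v set\v ril~\cite{Nes} and Dellamonica and R\"odl~\cite{DR}. Karamanlis and Kravaris~\cite{KK} study metric copies of cubes, paths and trees in dense subsets of spaces of the same kind. The case $k=1$ of Theorem~\ref{thm:grid} is a standard property of random graphs, and their use in the nonlinear Dvoretzky problem comes from~\cite{BFM,BLMN}. For versions of the Sauer--Shelah lemma over large alphabets see~\cite{Alo,HMMS}. The construction of $Y_\alpha$ adapts the trees of metric spaces of~\cite[Sec.~10]{MN13}.

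The trade-off between $2k$ and $n^{1/k}$ is familiar from distance oracles~\cite{TZ}, where its optimality rests on the girth conjecture of Erd\H{o}s. Our results are unconditional. The spaces that we construct have many short cycles, so they do not bear on that conjecture.

Theorems~\ref{thm:main} and~\ref{thm:exact} are exact because they concern one scale. We do not determine the exact exponent of $R(n,D)$, where all scales have to be handled together, and the bound~\eqref{eq:hilbert} is weak for $D$ close to $2$. We also do not answer Question~\ref{Q:ex} for arbitrary $H$.

\begin{question}
What is the exponent of $\ex(n,H)$ for a general finite metric space $H$? If $H$ is a connected graph and all its rescaled copies are forbidden, does the exponent still depend only on $\diam(H)$?
\end{question}

\section{Reduction to Theorem~\ref{thm:grid}}\label{sec:reduction}

In this section we assume Theorem~\ref{thm:grid} and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:color}. The next lemma is the argument of~\cite{Awe,LS}.

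\begin{lemma}\label{lem:carve}
Let $k\in\N$. Every $n$-point metric space has a subset of size at least $n^{1-1/k}$ that is a union of clusters of diameter at most $2k-2$, such that points in different clusters are at distance greater than $1$.
\end{lemma}

\begin{proof}
Let $W$ be the set of remaining points, initially the whole space. Choose $x\in W$ and put $W_j=\{y\in W: d(x,y)\le j\}$. Since $|W_0|=1$ and $|W_k|\le n$, some $j\in\{0,\ldots,k-1\}$ satisfies $|W_{j+1}|\le n^{1/k}|W_j|$. Declare $W_j$ to be a cluster, remove $W_{j+1}$ from $W$, and repeat until $W$ is empty. The points that remain after this step are at distance greater than $1$ from $W_j$. At each step at least a fraction $n^{-1/k}$ of the removed points is retained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from Theorem~\ref{thm:grid} and~\eqref{eq:frechet}. Since $H$ is connected, an isometric copy of $H$ in the set of Lemma~\ref{lem:carve} would lie in one cluster. This is impossible because $\diam(H)\ge 2k-1$.
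\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:color}]
Given an $n$-point space, repeatedly remove the subset provided by Lemma~\ref{lem:carve} and give it a new color. If $n_i$ points remain after $i$ steps, then $n_{i+1}\le n_i-n_i^{1-1/k}$. By concavity, $n_{i+1}^{1/k}\le n_i^{1/k}-1/k$. So at most $kn^{1/k}$ colors are used, and no color class contains a copy of $H$. A space with the required property therefore has more than $(r/k)^k$ points.

Conversely, fix $\e\in(0,1/k)$ and let $n$ be the least integer with $n^{1/k-\e}\ge r$. Every $r$-coloring of an $n$-point space has a class of size at least $n^{1-1/k+\e}$. For large $r$ we apply Theorem~\ref{thm:grid} with $m=|H|$, and then let $\e\to0$.
\end{proof}

\section{Powers of a graph and templates}\label{sec:templates}

Until the end of Section~\ref{sec:fiber} we fix $k,m,K\in\N$ and a graph $G$ on a vertex set $V$ of size $q\ge2$. We abbreviate $\Gamma^t=\Gamma_k^t$, with the convention that $\Gamma^0$ is a single point.

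For $u,v\in V$ let $\delta(u,v)$ be $0$ if $u=v$, let it be $1$ if $u$ and $v$ are adjacent, and let it be $2$ otherwise. This is a metric. The \emph{block} is $B=V^k$, and our space is $X=B^K$. Their metrics are
$$
d_B(b,b')=\sum_{j=1}^k\delta(b_j,b'_j)\qquad\text{and}\qquad d(x,x')=\max_{1\le i\le K}d_B(x_i,x'_i).
$$
Thus $X$ is integral, it has $q^{kK}$ points, and its diameter is at most $2k$. We give every power $B^\ell$ the same maximum metric, and $B^0$ is a single point.

A \emph{line in direction $j$} is a subset of $B$ obtained by fixing all coordinates except the $j$th, which is called its free coordinate. There are $kq^{k-1}$ lines. The distance between two points of a line is the $\delta$-distance between their free coordinates, so it is at most $2$.

A \emph{geodesic} is a sequence $\gamma=(\gamma_0,\ldots,\gamma_{2k})$ in $B$ such that $d_B(\gamma_s,\gamma_{s'})=|s-s'|$ for all $s,s'$. There are at most $q^{k(2k+1)}$ geodesics.

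\begin{definition}[Template]
A template of length $\ell\in\{0,\ldots,K\}$ is a sequence $T=(T_1,\ldots,T_\ell)$, each entry of which is a line or a geodesic. Its dimension is the number of entries that are geodesics.
\end{definition}

\begin{definition}[Realization]\label{def:realization}
Let $T$ be a template of length $\ell$ and dimension $t$. A realization of $T$ is a map $g:\Gamma^t\to B^\ell$ with the following properties.
\begin{itemize}
\item If $T_i=\gamma$ is the $j$th geodesic of $T$, counted from the left, then $g(a)_i=\gamma_{a_j}$ for all $a\in\Gamma^t$.
\item If $T_i$ is a line, then $g(a)_i\in T_i$ for all $a\in\Gamma^t$, and
\begin{equation}\label{eq:near}
\|a-a'\|_\infty\le1\implies d_B\big(g(a)_i,g(a')_i\big)\le1.
\end{equation}
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:isometric}
Every realization is an isometric embedding.
\end{lemma}

\begin{proof}
Let $a,a'\in\Gamma^t$ be distinct. The largest distance between $g(a)_i$ and $g(a')_i$ over the geodesic entries is exactly $\|a-a'\|_\infty$. A line entry contributes at most $1$ if $\|a-a'\|_\infty=1$, and at most $2$ in any case.
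\end{proof}

\begin{definition}[Shadow]\label{def:shadow}
Let $S\subseteq X$ and let $T$ be a template of length $\ell$ and dimension $t$. The shadow $S[T]$ is the set of $x\in B^{K-\ell}$ for which there is a realization $g$ of $T$ such that $(x,g(a))\in S$ for all $a\in\Gamma^t$.
\end{definition}

The realization in Definition~\ref{def:shadow} is allowed to depend on $x$. The shadow of the empty template is $S$ itself. By Lemma~\ref{lem:isometric}, if $S[T]\ne\emptyset$ for a template $T$ of dimension $m$, then $S$ contains an isometric copy of $\Gamma^m$.

We will use only the following property of $G$.

\begin{definition}[Rich graph]\label{def:rich}
Let $w\ge1$ and $M\ge3$ be integers. The graph $G$ is $(w,M)$-rich if the following holds. Whenever $A_1,\ldots,A_M\subseteq V$ are pairwise disjoint sets of size at most $w$, and $v_i\in A_i$ for each $i$, there are distinct indices $i,i',i''$ such that
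\begin{itemize}
\item every vertex of $A_{i'}$ is adjacent to every vertex of $A_i\cup A_{i''}$, and
\item $v_i$ is not adjacent to $v_{i''}$.
\end{itemize}
\end{definition}

\section{From templates to grids: proof of Theorem~\ref{thm:grid}}\label{sec:grid}

The proof rests on two lemmas, which are established in Sections~\ref{sec:fiber} and~\ref{sec:rich}. In the first of them, and throughout this section and the next, we assume that $G$ is $(w,M)$-rich and we use the notation
\begin{equation}\label{eq:parameters}
w=1+K(2k+1)^m,\qquad N=(w^2M)^w,\qquad C=2k(k+1).
\end{equation}
We write $(\gamma,T)$ or $(L,T)$ for the template obtained by placing a geodesic $\gamma$ or a line $L$ in front of $T$.

\begin{lemma}\label{lem:fiber}
Let $S\subseteq X$, and let $T$ be a template of length $\ell<K$ and dimension $t<m$. Suppose that $x\in B^{K-\ell-1}$ does not belong to $S[(\gamma,T)]$ for any geodesic $\gamma$. Then the fiber
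\begin{equation}\label{eq:fiber}
F_x=\{b\in B:\ (x,b)\in S[T]\}
\end{equation}
meets at least $|F_x|/N$ lines.
\end{lemma}

\begin{lemma}\label{lem:rich}
For every $w\in\N$ and $q\ge2$ there is a $(w,M)$-rich graph on $q$ vertices with $M\le C_w\log q$, where $C_w$ depends only on $w$.
\end{lemma}

Granting these lemmas, we first show that a template can always be extended at a controlled price.

\begin{lemma}\label{lem:extend}
Let $S\subseteq X$, and let $T$ be a template of length $\ell<K$ and dimension $t<m$. Then there is a geodesic $\gamma$ with
\begin{equation}\label{eq:geodesic step}
\big|S[(\gamma,T)]\big|\ge\frac{|S[T]|}{2q^{C}},
\end{equation}
or there is a line $L$ with
\begin{equation}\label{eq:line step}
\big|S[(L,T)]\big|\ge\frac{|S[T]|}{2kNq^{k-1}}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $S[T]\ne\emptyset$. Let $U\subseteq B^{K-\ell-1}$ be the union of the shadows $S[(\gamma,T)]$ over all geodesics $\gamma$. Note that $\sum_x|F_x|=|S[T]|$.

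Suppose first that $\sum_{x\in U}|F_x|\ge\frac12|S[T]|$. Each fiber has at most $q^k$ points, so $|U|\ge|S[T]|/(2q^k)$. There are at most $q^{k(2k+1)}$ geodesics, and $k+k(2k+1)=C$. Hence one of them satisfies~\eqref{eq:geodesic step}.

Otherwise $\sum_{x\notin U}|F_x|\ge\frac12|S[T]|$. By Lemma~\ref{lem:fiber}, there are then at least $|S[T]|/(2N)$ pairs $(x,L)$ such that the line $L$ meets $F_x$. So some line $L$ meets $F_x$ for at least $|S[T]|/(2kNq^{k-1})$ values of $x$. For such an $x$ choose $b\in F_x\cap L$, and choose a realization $g$ of $T$ witnessing that $(x,b)\in S[T]$. The map $a\mapsto(b,g(a))$ is a realization of $(L,T)$, and it witnesses that $x\in S[(L,T)]$. This proves~\eqref{eq:line step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
We claim that if $S\subseteq X$ contains no isometric copy of $\Gamma^m$, then
\begin{equation}\label{eq:quantitative}
|S|\le(2kN)^Kq^{(k-1)K+Cm}.
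\end{equation}
We may assume that $S\ne\emptyset$. Start from the empty template and apply Lemma~\ref{lem:extend} repeatedly. All the shadows obtained in this way are nonempty, so the dimension never reaches $m$. After $K$ steps we therefore arrive at a template $T$ of length $K$ and dimension $t<m$. Its shadow is a subset of the one-point set $B^0$. Hence
$$
1=|S[T]|\ge\frac{|S|}{(2q^C)^t(2kNq^{k-1})^{K-t}},
$$
which implies~\eqref{eq:quantitative}.

Given $k,m,\e$, fix $K$ with $Cm/(kK)<\e$. This fixes $w$ in~\eqref{eq:parameters}. For large $n$ let $q=\lceil n^{1/(kK)}\rceil$ and take $G$ from Lemma~\ref{lem:rich}. Then $(2kN)^K$ is bounded by a fixed power of $\log n$, so the right hand side of~\eqref{eq:quantitative} is at most
$$
n^{1-\frac1k+\frac{Cm}{kK}+o(1)}.
$$
This is smaller than $n^{1-\frac1k+\e}$ for large $n$. Since $|X|\ge n$, any $n$-point subset of $X$ has the required property.
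\end{proof}

\section{Fibers without geodesics: proof of Lemma~\ref{lem:fiber}}\label{sec:fiber}

We begin with a version for functions of the Erd\H{o}s--Rado sunflower lemma~\cite{ER}. The proof is the usual one.

\begin{lemma}\label{lem:sunflower}
Let $P$ be a set with $1\le|P|\le w$, and let $\Phi$ be a family of at least $(w^2M)^{|P|}$ distinct functions from $P$ to $V$. Then there are $Q\subseteq P$ and distinct $\varphi_1,\ldots,\varphi_M\in\Phi$ such that these functions coincide on $P\setminus Q$, and the sets $\varphi_1(Q),\ldots,\varphi_M(Q)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
We use induction on $|P|$. If $|P|=1$, take $Q=P$. If $|P|\ge2$, choose a maximal subfamily of $\Phi$ whose images are pairwise disjoint. If it has at least $M$ members, we again take $Q=P$. Otherwise the union $W$ of its images has fewer than $wM$ elements, and by maximality every $\varphi\in\Phi$ takes some value in $W$. Since $|P\times W|<w^2M$, there is $(z,u)\in P\times W$ such that $\varphi(z)=u$ for at least $(w^2M)^{|P|-1}$ members of $\Phi$. Their restrictions to $P\setminus\{z\}$ are distinct, and we apply the inductive hypothesis to these restrictions.
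\end{proof}

Now fix $S$, $T$ and $x$ as in Lemma~\ref{lem:fiber}, and write $F=F_x$. Let $I$ be the set of indices $i$ for which $T_i$ is a line. For each $b\in F$ fix a realization $g_b$ of $T$ such that
\begin{equation}\label{eq:witness}
\forall a\in\Gamma^t,\qquad (x,b,g_b(a))\in S.
\end{equation}

\begin{definition}[Compatible points and hinges]\label{def:hinge}
Two points $b,b'\in F$ are compatible if $d_B(b,b')\le1$ and, for all $i\in I$ and $a,a'\in\Gamma^t$,
\begin{equation}\label{eq:compatible}
\|a-a'\|_\infty\le1\implies d_B\big(g_b(a)_i,g_{b'}(a')_i\big)\le1.
\end{equation}
A triple $(b,b',b'')$ of points of $F$ is a $j$-hinge if the three points lie on one line in direction $j$, the point $b'$ is compatible with both $b$ and $b''$, and $d_B(b,b'')=2$.
\end{definition}

Compatibility is a symmetric relation. The next lemma is the only place where the richness of $G$ is used.

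\begin{lemma}\label{lem:hinge}
Among any $N$ points of $F$ that lie on one line in direction $j$, there are three that form a $j$-hinge.
\end{lemma}

\begin{proof}
Let $P=\{*\}\cup(I\times\Gamma^t)$, so that $|P|\le w$. To each of the given points $b$ attach the function $\varphi_b:P\to V$ for which $\varphi_b(*)=b_j$, and $\varphi_b(i,a)$ is the free coordinate of the point $g_b(a)_i$ on the line $T_i$. The values $\varphi_b(*)$ are distinct, so these $N$ functions are distinct.

Lemma~\ref{lem:sunflower} gives $Q\subseteq P$ and $M$ of the points such that their functions coincide on $P\setminus Q$ and the sets $A_b=\varphi_b(Q)$ are pairwise disjoint. Necessarily $*\in Q$, so $b_j\in A_b$. By Definition~\ref{def:rich}, these $M$ points include distinct $b,b',b''$ such that every vertex of $A_{b'}$ is adjacent to every vertex of $A_b\cup A_{b''}$, while $b_j$ is not adjacent to $b''_j$. In particular,
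$$
d_B(b,b')=d_B(b',b'')=1\qquad\text{and}\qquad d_B(b,b'')=2.
$$

It remains to check~\eqref{eq:compatible} for the pair $b,b'$; the pair $b'',b'$ is treated in the same way. Take $i\in I$ and $a,a'\in\Gamma^t$ with $\|a-a'\|_\infty\le1$. There are three cases.
\begin{itemize}
\item If $(i,a)\notin Q$, then $g_b(a)_i=g_{b'}(a)_i$, because these two points of the line $T_i$ have the same free coordinate. The required inequality is then~\eqref{eq:near} for $g_{b'}$.
\item If $(i,a')\notin Q$, then $g_{b'}(a')_i=g_b(a')_i$. The required inequality is then~\eqref{eq:near} for $g_b$.
\item If both $(i,a)$ and $(i,a')$ lie in $Q$, then $\varphi_b(i,a)\in A_b$ and $\varphi_{b'}(i,a')\in A_{b'}$ are adjacent. So $g_b(a)_i$ and $g_{b'}(a')_i$ are at distance $1$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fiber}]
Put $F^0=F$. For $j=1,\ldots,k$, let $F^j$ be the set of $b''\in F$ for which there is a $j$-hinge $(b,b',b'')$ with $b\in F^{j-1}$.

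We claim that $F^k=\emptyset$. If not, then by tracing back the definition we find $\gamma_0,\ldots,\gamma_{2k}\in F$ such that $(\gamma_{2j-2},\gamma_{2j-1},\gamma_{2j})$ is a $j$-hinge for each $j$. Consecutive points of this sequence are compatible, and in particular they are at distance at most $1$. The $j$th coordinate changes only within the $j$th hinge, where its first and last values are at $\delta$-distance $2$. Hence $d_B(\gamma_0,\gamma_{2k})=2k$, and by the triangle inequality $\gamma=(\gamma_0,\ldots,\gamma_{2k})$ is a geodesic.

Identify $\Gamma^{t+1}$ with $\{0,\ldots,2k\}\times\Gamma^t$ and define
$$
g(s,a)=\big(\gamma_s,g_{\gamma_s}(a)\big)\in B^{\ell+1}.
$$
This is a realization of $(\gamma,T)$. Indeed, its values at the geodesic entries are as required, and its values at the line entries lie on the prescribed lines. For neighboring points $(s,a)$ and $(s',a')$, condition~\eqref{eq:near} holds when $s=s'$ because $g_{\gamma_s}$ is a realization, and it holds when $|s-s'|=1$ by~\eqref{eq:compatible}. Now~\eqref{eq:witness} gives $x\in S[(\gamma,T)]$, contrary to our assumption. This proves the claim.

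It follows that
\begin{equation}\label{eq:cover F}
F=\bigcup_{j=1}^k\big(F^{j-1}\setminus F^j\big).
\end{equation}
A line in direction $j$ contains fewer than $N$ points of $F^{j-1}\setminus F^j$. Otherwise Lemma~\ref{lem:hinge} would produce a $j$-hinge $(b,b',b'')$ inside $F^{j-1}\setminus F^j$, and then $b''\in F^j$ by definition. So $|F^{j-1}\setminus F^j|$ is at most $N$ times the number of lines in direction $j$ that meet $F$. Summing over $j$ and using~\eqref{eq:cover F} completes the proof.
\end{proof}

\section{Rich graphs: proof of Lemma~\ref{lem:rich}}\label{sec:rich}

\begin{proof}[Proof of Lemma~\ref{lem:rich}]
Put
$$
\pi_0=2^{-2w^2-1},\qquad h=\left\lceil\frac{4w\log q}{\pi_0}\right\rceil,\qquad M=3h.
$$
Let $G$ be the random graph on $q$ vertices in which each pair is an edge independently with probability $1/2$.

Fix sets $A_1,\ldots,A_M$ and vertices $v_i\in A_i$ as in Definition~\ref{def:rich}. Split the indices into three groups of size $h$, each identified with $\Z_h$. For $y,z\in\Z_h$ consider the triple $(i,i',i'')$ that consists of $y$ in the first group, $z$ in the second and $y+z$ in the third. Two of these $h^2$ triples have at most one index in common.

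The event that a given triple satisfies the two conditions of Definition~\ref{def:rich} prescribes the status of at most $2w^2+1$ pairs of vertices. Each of these pairs joins two different sets of the triple. Since the sets $A_i$ are disjoint, the $h^2$ events depend on disjoint collections of pairs. So they are independent, and each has probability at least $\pi_0$. The probability that none of them occurs is at most $e^{-\pi_0h^2}$.

A pair $(A_i,v_i)$ is determined by a sequence of $w$ vertices that starts with $v_i$ and lists $A_i$, possibly with repetitions. So there are at most $q^{3wh}$ choices of the sets and vertices. The probability that $G$ is not $(w,M)$-rich is therefore at most
$$
q^{3wh}e^{-\pi_0h^2}\le q^{-wh}<1.\qedhere
$$
\end{proof}

\begin{remark}
With probability tending to $1$ as $q\to\infty$, the graph $G$ also has diameter $2$. In that case $X$ is itself a graph metric: it is the $K$th strong power of the $k$th Cartesian power of $G$. So the space in Corollary~\ref{cor:color} can be taken to be a graph.
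\end{remark}

\section{Target spaces: proofs of Theorems~\ref{thm:targets} and~\ref{thm:exact}}\label{sec:targets}

For $\Delta,m\in\N$ give the torus $\Z_{2\Delta}^m$ the maximum of the cycle distances in its $m$ coordinates. This is an integral metric space of diameter $\Delta$. The following lemma is a variant of the Hilbertian metric cotype inequality of~\cite{MN08}, arranged so that no constant factor is lost.

\begin{lemma}\label{lem:torus}
Let $\Delta\in\N$, $1\le D<\Delta$ and $p\in[1,2]$. If $m$ is large enough then $\Z_{2\Delta}^m$ does not embed into $L_p$ with distortion $D$.
\end{lemma}

\begin{proof}
Put $\lambda=\cos^2(\pi/(2\Delta))$ and $\tau=(1-\lambda)/2>0$. Let $x,\xi,\eta\in\Z_{2\Delta}^m$ be independent random vectors with independent coordinates, distributed as follows. The vector $x$ is uniform. Each $\xi_j$ is $0$ with probability $1/2$, and is $1$ or $-1$ with probability $1/4$ each. Each $\eta_j$ is $\Delta$ with probability $\tau$, and is $0$ otherwise.

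For $y\in\Z_{2\Delta}^m$ let $\chi_y(x)=\exp(\pi i\langle x,y\rangle/\Delta)$, and let $\sigma(y)$ be the number of odd coordinates of $y$. Then
$$
\E\chi_y(\xi)=\prod_{j=1}^m\cos^2\Big(\frac{\pi y_j}{2\Delta}\Big)\le\lambda^{\sigma(y)}=(1-2\tau)^{\sigma(y)}=\E\chi_y(\eta).
$$
By Parseval's identity, every function $f$ from the torus to a Hilbert space satisfies
\begin{align*}
\E\|f(x+\eta)-f(x)\|^2&=2\sum_y\big(1-\E\chi_y(\eta)\big)\|\widehat f(y)\|^2\\
&\le2\sum_y\big(1-\E\chi_y(\xi)\big)\|\widehat f(y)\|^2=\E\|f(x+\xi)-f(x)\|^2.
\end{align*}
For $p\in[1,2]$ the metric $\|u-v\|_p^{p/2}$ on $L_p$ embeds isometrically into Hilbert space~\cite{Sch}. Hence every $f:\Z_{2\Delta}^m\to L_p$ satisfies
$$
\E\|f(x+\eta)-f(x)\|_p^p\le\E\|f(x+\xi)-f(x)\|_p^p.
$$
The distance from $x$ to $x+\xi$ is at most $1$, and the distance from $x$ to $x+\eta$ is $\Delta$ unless $\eta=0$. If $f$ has distortion $D$, it follows that $\Delta^p\big(1-(1-\tau)^m\big)\le D^p$. This fails for large $m$.
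\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:targets}]
In each case we verify the hypothesis of Corollary~\ref{cor:general}. For (a), we have $D<2k$, so Lemma~\ref{lem:torus} applies with $\Delta=2k$.

For (b) and (c), consider the following inequality for functions $f$ from $\Z_{2\Delta}^m$ to a metric space $(Y,d_Y)$:
\begin{equation}\label{eq:cotype}
\bigg(\sum_{j=1}^m\E\, d_Y\big(f(x+\Delta e_j),f(x)\big)^p\bigg)^{\frac1p}\le A\Big(\E\, d_Y\big(f(x+\zeta),f(x)\big)^p\Big)^{\frac1p}.
\end{equation}
Here $e_1,\ldots,e_m$ is the standard basis, and $x\in\Z_{2\Delta}^m$ and $\zeta\in\{-1,1\}^m$ are uniform and independent. If~\eqref{eq:cotype} holds for all $f$, then an embedding of the torus into $Y$ with distortion $D$ forces
\begin{equation}\label{eq:forced}
D\ge\frac{\Delta m^{1/p}}{A}.
\end{equation}

Eskenazis, Mendel and Naor~\cite[Thm.~5 and Cor.~7]{EMN} proved that~\eqref{eq:cotype} holds with $A=4m^{1/p}+\beta\Delta$, for all $m$ and all even $\Delta$, whenever $Y$ is $p$-barycentric with constant $\beta$. As recalled in~\cite{EMN}, this covers all complete $\mathrm{CAT}(0)$ spaces, with $p=2$ and $\beta=1$. It also covers $L_p$ for $p\in(2,\infty)$, with $\beta=2$. Take $\Delta=2k$. As $m\to\infty$ the right hand side of~\eqref{eq:forced} tends to $k/2$, which exceeds $D$ when $k=\lfloor2D\rfloor+1$. This proves (b).

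A Banach space $E$ of nontrivial type is $K$-convex~\cite{Pis} and has some finite cotype $p\ge2$. By the theorem of Mendel and Naor~\cite[Sec.~4]{MN08}, in the form stated in~\cite[Sec.~1.2]{EMN}, there is then a constant $A_E\ge1$ with the following property. For every $m$ there is an integer $\Delta\le A_Em^{1/p}$ for which~\eqref{eq:cotype} holds with $A=A_E\Delta$. Take $m=\lfloor(A_ED)^p\rfloor+1$. Then~\eqref{eq:forced} fails, while $\Delta\le2A_E^2D$. So (c) holds with $k=\lceil\Delta/2\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Finite ultrametric spaces embed isometrically into Hilbert space~\cite{VT}, which in turn embeds isometrically into $L_p$. It therefore suffices to prove the lower bound for ultrametric targets and the upper bound for $L_p$, where $p\in[1,2]$. Note that $2k-2\le D<2k\le2D$.

Given an $n$-point integral space $(Z,d)$ of diameter at most $2D$, take the subset provided by Lemma~\ref{lem:carve}. For distinct points $x,y$ of this subset, let $\rho(x,y)=D$ if they lie in the same cluster, and let $\rho(x,y)=2D$ otherwise. This defines an ultrametric. In the first case $1\le d(x,y)\le D$, and in the second $2\le d(x,y)\le2D$. So $d\le\rho\le Dd$, which proves the lower bound.

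The spaces of Theorem~\ref{thm:grid} are integral and have diameter at most $2k\le2D$. By Lemma~\ref{lem:torus} with $\Delta=2k$ and the embedding~\eqref{eq:frechet}, some grid $\Gamma_k^m$ does not embed into $L_p$ with distortion $D$. Theorem~\ref{thm:grid} now gives the upper bound.
\end{proof}

\section{A universal fractal: proof of Theorem~\ref{thm:haus}}\label{sec:fractal}

We arrange the spaces of Theorem~\ref{thm:grid} along a tree, as in~\cite[Sec.~10]{MN13}. To handle all values of $k$ and $m$ at once, we use each space for so many consecutive levels that the earlier levels become negligible.

\subsection{The construction}

Let $(k_e,m_e)_{e=1}^\infty$ be a sequence in which every element of $\N^2$ occurs infinitely often. For each $e$ let $X_e$ be a space given by Theorem~\ref{thm:grid} with parameters $k_e$, $m_e$ and $\e=1/e$. Choose it so large that its cardinality $n_e$ satisfies $n_e^{1/\alpha}\ge2k_e$. Put $P_0=1$, and choose $t_1,t_2,\ldots\in\N$ inductively so that the numbers $P_e=P_{e-1}n_e^{t_e}$ satisfy
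\begin{equation}\label{eq:epochs}
P_e\ge\max\{P_{e-1},2k_{e+1}\}^e.
\end{equation}

Let $(Z_j,d_j)_{j=1}^\infty$ be the sequence that consists of $t_1$ copies of $X_1$, then $t_2$ copies of $X_2$, and so on. We call the indices of the copies of $X_e$ the $e$th \emph{epoch}, and for $j$ in this epoch we write $\kappa_j=2k_e$. Thus the nonzero values of $d_j$ lie in $[1,\kappa_j]$. Define
$$
Y_\alpha=\prod_{j=1}^\infty Z_j\qquad\text{and}\qquad s_j=\prod_{i<j}|Z_i|^{-1/\alpha}.
$$
If $x,y\in Y_\alpha$ first differ in the $j$th coordinate, put
$$
\rho(x,y)=\frac{s_j}{\kappa_j}\,d_j(x_j,y_j)\in\Big[\frac{s_j}{\kappa_j},s_j\Big].
$$

Our choice of $n_e$ gives $s_{j+1}\le s_j/\kappa_j$. To check the triangle inequality, take three distinct points and let $j$ be the first coordinate in which they do not all agree. If their $j$th coordinates are distinct, we use the triangle inequality for $d_j$. Otherwise two of the three distances are equal and at least $s_j/\kappa_j$, and the third is at most $s_{j+1}$. So $\rho$ is a metric. It induces the product topology, and hence $(Y_\alpha,\rho)$ is compact.

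\subsection{The dimension of $Y_\alpha$}

Fixing the first $j-1$ coordinates partitions $Y_\alpha$ into $s_j^{-\alpha}$ sets of diameter at most $s_j$. Hence $\dim_H(Y_\alpha)\le\alpha$.

For the reverse inequality, let $\mu$ be the product of the uniform probability measures on the sets $Z_j$. It has no atoms. Let $A\subseteq Y_\alpha$ be a Borel set with at least two points, and let $j$ be the first coordinate that is not constant on $A$. Then
$$
\mu(A)\le s_j^\alpha\qquad\text{and}\qquad\diam(A)\ge\frac{s_j}{\kappa_j}.
$$
If $j$ belongs to epoch $e+1$, then~\eqref{eq:epochs} gives $\kappa_j\le P_e^{1/e}\le s_j^{-\alpha/e}$. So for every $\theta>0$ we have $s_j/\kappa_j\ge s_j^{1+\theta}$ for all but finitely many $j$. Consequently there is $C_\theta$ such that $\mu(A)\le C_\theta\diam(A)^{\alpha/(1+\theta)}$ for all Borel sets $A$. Summing this bound over an arbitrary cover of $Y_\alpha$ by closed sets shows that $\dim_H(Y_\alpha)\ge\alpha/(1+\theta)$. Hence $\dim_H(Y_\alpha)=\alpha$.

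\subsection{Subsets that omit a grid}

By~\eqref{eq:frechet}, it remains to show that if $S\subseteq Y_\alpha$ contains no rescaled copy of $\Gamma_k^m$, then $\dim_H(S)\le(1-1/k)\alpha$.

Take $e$ with $(k_e,m_e)=(k,m)$, and take $j$ in the $e$th epoch. Fix values of the first $j-1$ coordinates. Let $W\subseteq Z_j=X_e$ be the set of $j$th coordinates of those points of $S$ that begin with these values. Choosing one such point for each element of $W$ gives a rescaled copy of $W$ inside $S$. So $W$ contains no isometric copy of $\Gamma_k^m$, and therefore
$$
|W|<n_e^{1-\frac1k+\frac1e}.
$$

We apply this bound at each level of the epoch. The number of different initial segments of points of $S$, up to the end of the $e$th epoch, is then at most
$$
P_{e-1}\,n_e^{t_e\left(1-\frac1k+\frac1e\right)}\stackrel{\eqref{eq:epochs}}{\le}P_e^{1-\frac1k+\frac2e}.
$$
The points with a given such initial segment form a set of diameter at most $P_e^{-1/\alpha}$. If $\beta>(1-1/k)\alpha$, then the sum of the $\beta$th powers of the diameters in this cover of $S$ is at most
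$$
P_e^{1-\frac1k+\frac2e-\frac\beta\alpha}.
$$
This tends to $0$ as $e\to\infty$ along the indices with $(k_e,m_e)=(k,m)$. Hence $\dim_H(S)\le\beta$, and Theorem~\ref{thm:haus} follows.\qed

\end{document}
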